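# Equivalences of singularity categories of isolated complete intersections come from ring isomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a field of characteristic zero, we prove that a complete isolated complete intersection singularity of codimension at least two is determined by its dg singularity category. Moreover, every equivalence between such categories is induced by a ring isomorphism, up to a shift. The second statement also holds for hypersurfaces of equal dimension over an algebraically closed field.

## 1. Introduction

Let $k$ be a field of characteristic zero. A *complete local algebra* is a commutative Noetherian complete local $k$-algebra with residue field $k$. Write $D_{sg}(R)$ for the $k$-linear dg quotient $D^b(R)/\mathrm{Perf}(R)$. Unless called strict, functors are morphisms in the homotopy category $\mathrm{Hqe}$ of dg categories. Equivalences are isomorphisms in $\mathrm{Hqe}$.

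Does $D_{sg}(R)$ determine $R$? The best results known to us are the following.

* Hua and Keller [HK, Thm. 5.9] proved that it does for complex isolated **hypersurface** singularities of a fixed dimension. They identify $HH^0$ with the Tjurina algebra and apply the Mather–Yau theorem. Takashima [Tk] treats simple hypersurface singularities in positive characteristic.
* Kalck [Ka] showed that the only other partners of a complex isolated hypersurface singularity come from Knörrer periodicity. He notes that Knörrer's are the only known nontrivial equivalences between Gorenstein singularities.
* For isolated Gorenstein singularities that are not hypersurfaces, the category determines the dimension [Ka, Pu]. It also detects complete intersections and their codimension [Pu].

To our knowledge, reconstruction was open for complete intersections of codimension at least two. Moreover, the Mather–Yau argument does not describe the equivalences themselves, even for hypersurfaces. We settle both problems. Codimension means embedding dimension minus dimension, and Artinian rings count as isolated singularities.

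**Theorem A.** *Let $R$ and $S$ be complete local algebras, with $R$ a complete intersection of codimension $c\ge1$ having an isolated singularity. If $c=1$, assume that $k$ is algebraically closed and $\dim S=\dim R$. Then every equivalence $F:D_{sg}(R)\to D_{sg}(S)$ has the form*
$$F=\varphi_*[p],$$
*where $p\in\mathbb Z$ and $\varphi_*$ is restriction of scalars along a $k$-algebra isomorphism $\varphi:S\to R$. In particular, $R\cong S$.*

For $c\geq2$, no further hypothesis on $S$ or $k$ is needed.

**Corollary B.** *For $R$ and $k$ as in Theorem A, the autoequivalence group of $D_{sg}(R)$ is generated by $\mathrm{Aut}_k(R)$ and the shift. If $c\ge2$ and $\varphi_*[p]=\mathrm{id}$, then $p=0$ and $\varphi$ is the identity modulo the Jacobian ideal.*

**Corollary C.** *Let $B,B'$ be the homogeneous coordinate rings of smooth nondegenerate projective complete intersections of codimension at least two. Suppose there is an equivalence $D_{sg}^{gr}(B)\simeq D_{sg}^{gr}(B')$ commuting with the degree shift. Then the two varieties are projectively equivalent.*

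In the Fano case, $D_{sg}^{gr}(B)$ is the Kuznetsov component [O2]. Corollary C is thus a higher-codimension form of the Torelli theorems of Huybrechts–Rennemo [HR] and Pirozhkov [Pi]. For various Fano families, stronger statements without the degree shift are known; see for example [LZ, El].

We do not treat unenhanced triangle equivalences, or Gorenstein rings $R$ that are not complete intersections.

**Method.** Raskin [Ra] describes coherent sheaves on a formal complete intersection as modules over its tangent dg Lie algebra. His key idea is that Koszul duality produces complete objects, whose finiteness can then be checked on a derived closed fibre.

We apply this idea to functors. Koszul duality turns $F$ into a complete family of objects over $R$, which is a complex of finite free $R\widehat\otimes S$-modules. The Poincaré–Birkhoff–Witt basis on the closed fibre determines the endomorphisms of a suitable lift of this kernel. This forces the kernel to be a graph.

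We also borrow the following ideas:

* kernels for matrix factorizations [Dy], and tensoring with a Koszul complex of null-homotopic elements [DM];
* obstruction theory for lifting modules [ADS] (compare the deformation of equivalences in [LZ]);
* the proof of Tougeron's implicit function theorem [To].

## 2. Preliminaries

Write $R=Q/(f_1,\dots,f_c)$, where $Q=k[[x_1,\dots,x_n]]$, $\mathfrak m=(x)$ and $f_l\in\mathfrak m^2$. Put $d=n-c$.

In Theorem A, the category $D_{sg}(S)$ is Hom-finite, so $S$ is Gorenstein [AV, 6.4]. By [Pu], it is a complete intersection of codimension $c$ with an isolated singularity. Write $S=Q'/(g_1,\dots,g_c)$, with $Q'=k[[y_1,\dots,y_{n'}]]$ and $g_l\in(y)^2$. Put
$$\Lambda=k[[x,y]],\qquad P=\Lambda/(f,g)=R\widehat\otimes S .$$

It suffices to prove the theorem for one of $F$ and $F^{-1}$. We may therefore assume:

$(*)$ $\;n'\le n$; and if $c=1$, the rank of the Hessian of $f$ at $0$ is at most that of $g$.

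### Complete resolutions

For a Gorenstein local ring $R$, let $\mathcal T(R)$ be the dg category of acyclic complexes of finite free modules. A complete resolution of an object of $D^b(R)$ is a chain map $\gamma:T\to L$, bijective in degrees $\ll0$, where $T\in\mathcal T(R)$ and $L$ is a free resolution. We also use this name for $T$ itself.

Complete resolutions form a dg category, whose morphisms are the triangular morphisms between the cones. Projection to $L$ identifies this category with $D^b(R)$. Projection to $T$ induces Buchweitz's equivalence $D_{sg}(R)\simeq\mathcal T(R)$ [Bu]. We write $\widehat{\mathrm{Ext}}$ for graded morphisms in $D_{sg}$. It agrees with $\mathrm{Ext}$ in large degrees.

### Factorizations

Let $U$ be a Gorenstein local ring, and let $t_1,\dots,t_c$ be variables of degree $2$. A *factorization* of a linear form $W\in U[t]$ is a finite free graded $U[t]$-module with an endomorphism $\delta$ of degree one such that $\delta^2=W$.

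Let $v=(v_1,\dots,v_c)$ be a regular sequence in $U$. Let $M,M'$ be finitely generated $U/(v)$-modules of finite projective dimension over $U$. A finite $U$-free resolution of $M$ with a system of higher homotopies gives a factorization $Y_M$ of $t\cdot v$. We use the standard formulas [Ei, §7], [AB], [BW]:
$$\mathrm{Ext}^*_{U/(v)}(M,M')=H^*\mathrm{Hom}(Y_M,M'[t])=H^*\mathrm{Hom}(Y_M,Y_{M'}),\tag{1}$$
$$\widehat{\mathrm{Ext}}{}^*_{U/(v)}(M,M')=H^*\big(\check C\otimes\mathrm{Hom}(Y_M,M'[t])\big).\tag{2}$$
Here $\check C=(\bigoplus U[t]_{t_l}\to\bigoplus U[t]_{t_lt_m}\to\cdots)$ is the Čech complex. In both formulas $t_l$ acts as the Eisenbud operator of $v_l$. These operators are natural and central. Formula (1) respects products and extension classes.

For a dg $U[t]$-module $C$, let $\mathcal H^i(C)$ be the sheaf on $\mathbb P^{c-1}_U$ associated with $\bigoplus_jH^{i+2j}(C)$. Then $\mathcal H^{i+2}=\mathcal H^i(1)$, and there is a spectral sequence
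$$E_2^{q,i}=H^q(\mathbb P_U^{c-1},\mathcal H^i(C))\Longrightarrow H^{q+i}(\check C\otimes C).\tag{3}$$
If $H^*(C)$ is finitely generated, then $H^i(C)=H^i(\check C\otimes C)=H^0(\mathcal H^i(C))$ for $i\gg0$.

At a point $\mathfrak p\in\mathbb P_U^{c-1}$ with $t_l\ne0$, set $t_l=1$ and localize. This gives a $\mathbb Z/2$-graded object $C_{\mathfrak p}$ over the local ring $\mathcal O_{\mathfrak p}$. A finite free factorization over a local ring is the sum of a contractible one and a *reduced* one, meaning that $\delta$ has entries in the maximal ideal. We use three elementary facts.

**(F1)** Over a regular local ring, a quasi-isomorphism between reduced finite free $\mathbb Z/2$-graded complexes is an isomorphism. Indeed, its cone stays acyclic modulo a regular system of parameters.

**(F2)** If $z_1,\dots,z_r$ act null-homotopically on a complex $C$, then $C\otimes\mathrm{Kos}(z)\cong C\otimes\bigwedge k^r$, with zero differential on the exterior algebra. Indeed, the cone of a null-homotopic map splits.

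**(F3)** If the differential of $\mathrm{End}(N)$ vanishes modulo an ideal, then so does $\delta_N$. To see this, apply the differential to the projection onto the even part of $N$.

Finally, completeness enters through the following lemma.

**Lemma 2.1.** *Let $(U,\mathfrak n)$ be a complete local algebra. Let $C$ be a complex with terms $V^i\widehat\otimes U=\varprojlim_j V^i\otimes_k U/\mathfrak n^j$ and $U$-linear differential. If $H^i(C/\mathfrak nC)=0$, then $H^i(C)=0$.*

*Proof.* We have $\mathfrak n^jC/\mathfrak n^{j+1}C=(C/\mathfrak nC)\otimes_k\mathfrak n^j/\mathfrak n^{j+1}$. So a cycle in $\mathfrak n^jC^i$ is congruent, modulo $\mathfrak n^{j+1}$, to the boundary of an element of $\mathfrak n^jC^{i-1}$. Iterate and sum. ∎

## 3. The critical scheme

Let $I\subset Q$ be the ideal of maximal minors of the Jacobian matrix $df:Q^n\to Q^c$. Since the singularity is isolated, $R/IR$ has finite length. Put
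$$w_i=\sum_l t_l\,\frac{\partial f_l}{\partial x_i},\qquad \mathbb P=\mathbb P_Q^{c-1},\qquad Z=V(w_1,\dots,w_n)\subset\mathbb P .$$
Let $\mathcal J$ be the ideal sheaf of $Z$. The scheme $Z$ lies over $V(I)$. It contains the closed fibre $\mathbb P_0=\mathbb P_k^{c-1}$, and hence all closed points of $\mathbb P$.

**Lemma 3.1.** *The $w_i$ form a regular sequence at every closed point $\mathfrak p$ of $\mathbb P$.*

*Proof.* This is the usual isotropy argument for conormal varieties. The ring $\mathcal O_{\mathbb P,\mathfrak p}$ is regular of dimension $n+c-1$. It therefore suffices to show $\dim D\le c-1$ whenever $D$ is the quotient of $\widehat{\mathcal O}_{Z,\mathfrak p}$ by a minimal prime.

Say $t_1\neq0$ at $\mathfrak p$, and put $\theta_l=t_l/t_1$. The ring $D$ has coefficient field $k(\mathfrak p)$. As $R/IR$ has finite length, the $f_l$ and the $\theta_l-\theta_l(\mathfrak p)$ generate an ideal of finite colength in $D$.

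Let $\Omega$ be the module of continuous differentials of $D$, tensored with the fraction field. In characteristic zero, $\Omega$ has dimension $\dim D$ and is spanned by the $df_l$ and $d\theta_l$. The equations $w_i=0$ give
$$df_1+\sum_{l\ge2}\theta_l\,df_l=0,\qquad\text{hence}\qquad \sum_{l\ge2}d\theta_l\wedge df_l=0 .$$
Thus $\Omega^*$ is an isotropic subspace of a symplectic space of dimension $2(c-1)$. ∎

In particular, the Koszul complex on $w$ resolves $\mathcal O_Z$, and $(\mathcal J/\mathcal J^2)(1)$ is free over $\mathcal O_Z$ on the $w_i$.

**Lemma 3.2.** *Let $\mathcal L$ be a line bundle on $Z$ with $\mathcal L|_{\mathbb P_0}\cong\mathcal O(j)$. Then $R\Gamma(Z,\mathcal L)$ is represented by a complex of finite free $Q$-modules in degrees*
$$[-\max(j,d+1),\ \max(0,-j-1)].$$
*If $j\ge0$, then $H^0(Z,\mathcal L)\otimes_Qk\cong H^0(\mathbb P_0,\mathcal O(j))$. If $j=0$, then $\mathcal L$ is trivial.*

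*Proof.* The complex $R\Gamma(Z,\mathcal L)$ is perfect. The terms of its minimal model are given by the cohomology of $R\Gamma(\mathcal L\otimes^L_Qk)$. Since the $w_i$ vanish on $\mathbb P_0$, the Koszul resolution gives
$$\mathcal Tor^Q_r(\mathcal L,k)=\mathcal L\otimes_{\mathcal O_Z}\mathcal Tor_r^Q(\mathcal O_Z,k)=\mathcal O_{\mathbb P_0}(j-r)^{\binom nr}.$$
The group $H^q$ of this sheaf contributes in degree $q-r$. It vanishes unless $q=0$ and $r\le j$, or $q=c-1$ and $j+c\le r\le n$. This gives the stated range.

For $j\ge0$, the only contribution in degree $\ge0$ has $q=r=0$. This gives the second assertion. For $j=0$, a lift of the section $1$ generates $\mathcal L$ at all closed points. ∎

**Lemma 3.3.** *We have $H^0(Z,\mathcal O_Z)=Q/I$. Every global section of $\mathcal J^2(1)$ has the form $\sum b_iw_i$ with $b_i\in I$.*

*Proof.* The derived direct image of the Koszul complex on $w$ is the Eagon–Northcott complex of $df$ [We, §6.1], whose $H^0$ is $Q/I$. This proves the first assertion, and shows that $H^0(\mathcal J)=I$.

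We have $H^q(\mathbb P,\mathcal O(-q))=0$ for all $q\geq1$. The Koszul resolution
$$\cdots\to\mathcal O(-1)^{\binom n2}\to\mathcal O^n\to\mathcal J(1)\to0$$
therefore shows that every section of $\mathcal J(1)$ is $\sum b_iw_i$ with $b_i\in Q$. If the section lies in $\mathcal J^2(1)$, freeness of $(\mathcal J/\mathcal J^2)(1)$ gives $b_i\in H^0(\mathcal J)=I$. ∎

Put $\mathsf H^*=\widehat{\mathrm{Ext}}{}^*_{R\widehat\otimes R}(R,R)$.

**Lemma 3.4.** *The $R$-module $\mathsf H^0$ has $R/IR$ as a direct summand. If $d\ge1$ or $c=1$, then $\mathsf H^2$ is generated by $c$ elements.*

*Proof.* Apply (2) with $U=R[[y_1,\dots,y_n]]$ and $v=f(y)$. Write $t\cdot f(y)=\sum(y_i-x_i)\gamma_i$ with $\gamma_i\equiv w_i$ modulo $(y-x)$. The associated Koszul factorization is $Y_R$, and
$$\mathrm{Hom}(Y_R,R[t])=\mathrm{Kos}(w;R[t]),$$
with exterior generators in degree one. Decompose this complex by $j=$ exterior degree plus polynomial degree. We obtain
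$$\mathsf H^m=\bigoplus_{j\in\mathbb Z}H^{m-2j}(C_j),\qquad C_j=R\Gamma(Z,\mathcal O_Z(j))\otimes^L_QR .$$
Lemmas 3.2 and 3.3 give $H^0(C_0)=R/IR$.

Take $m=2$. By Lemma 3.2, the summands with $j\le0$ vanish, and the summand with $j=1$ is generated by $c$ elements.

Let $j\ge2$. The complex $C_j$ has finite length homology, and $R$ has depth $d$. By Lemma 3.2 and the acyclicity lemma, $H^{-i}(C_j)=0$ for $i>\max(j-d,1)$. If $d\ge1$, this covers $i=2j-2$. If $c=1$, then $C_j\cong C_0$, so the vanishing holds for all $i>1$. ∎

## 4. Kernels from Koszul duality

Let $T$ be a complex of finite free $P$-modules, with chosen bases, and put $X=T/\mathfrak mT$. We attach three families of classes to $T$.

* The coefficient of $x_i$ in the differential gives $\xi_i\in H^1\mathrm{End}_S(X)$.
* The Eisenbud operators of $f_l$ give $\tau_l\in H^2\mathrm{End}_P(T)$.
* The Eisenbud operators of $g_l$ give $s_l\in H^2\mathrm{End}_P(T)$.

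We also write $\tau_l,s_l$ for the images in $H^2\mathrm{End}_S(X)$. The *PBW monomials* are the products $\xi_{i_1}\cdots\xi_{i_r}\tau^\beta$ with $i_1<\dots<i_r$ and $\beta\in\mathbb N^c$.

**Proposition 4.1.** *Each functor $F:D_{sg}(R)\to D_{sg}(S)$ has a kernel $T_F\in\mathcal T(P)$, with $X=T_F/\mathfrak mT_F$ acyclic and representing $F(k)$, such that the following hold.*

1. *$F=G$ if and only if $T_F$ and $T_G$ are homotopy equivalent.*
2. *For an isomorphism $\varphi:S\to R$, the kernel of $\varphi_*[p]$ is the complete resolution of $R[p]$, with $S$ acting through $\varphi$.*
3. *If $F$ is an equivalence, then $H^*\mathrm{End}_P(T_F)\cong\mathsf H^*$ as graded $R$-modules.*
4. *If $F$ is an equivalence, the PBW monomials are linearly independent in $H^*\mathrm{End}_S(X)$ and span it in large degrees.*

*Proof.* **The Koszul dual algebra.** Let $\mathfrak m_R^\vee$ be the continuous dual of the maximal ideal of $R$. Let $A$ be the cobar construction: the tensor algebra on $\mathfrak m_R^\vee[-1]$, with differential dual to multiplication.

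The filtration of the generators by the $(\mathfrak m_R/\mathfrak m_R^j)^*$ makes $A$ semi-free. Hence $A$ is cofibrant as a dg category with one object. Its cohomology computes $\mathrm{Ext}^*(k,k)$ in $\mathfrak m$-torsion $R$-modules. Injective torsion modules are injective $R$-modules, so $H^*(A)\cong\mathrm{Ext}^*_R(k,k)$.

For a dg algebra $E$, strict maps $A\to E$ correspond to solutions $\mu\in E^1\widehat\otimes\mathfrak m_R$ of $d\mu+\mu^2=0$. For a complex $X$ of finite free $S$-modules,
$$\mathrm{End}_S(X)\widehat\otimes R=\mathrm{End}_P(X\otimes_SP).$$
So strict maps $A\to\mathrm{End}_S(X)$ are the same as differentials on $X\otimes_SP$ that lift the differential of $X$. If $X$ is acyclic, so is the resulting complex, by Lemma 2.1.

The classes $\xi_i,\tau_l$ on $X$ come from universal classes in $H^*(A)$. Namely, lift the universal solution to $\tilde\mu\in A^1\widehat\otimes\mathfrak m$ and write
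$$\tilde\mu\equiv\sum\xi_ix_i \pmod{\mathfrak m^2},\qquad d\tilde\mu+\tilde\mu^2\equiv\sum\tau_lf_l\pmod{\mathfrak m(f)}.$$
The $\xi_i$ are cocycles by the equation for $\mu$, and the $\tau_l$ are cocycles by the Bianchi identity.

**The diagonal.** Take a complete resolution of $Q=k[[x,x']]/(x'-x)$ over $k[[x,x']]/(f(x')-f(x))$. Both $f(x)$ and $x$ are regular sequences on this ring and on $Q$. Reduction modulo $f(x)$ gives a complete resolution $T_\Delta\to L_\Delta$ of $R$ over $R\widehat\otimes R$. Further reduction modulo $x$ gives a complete resolution of $k$ over $R$.

The cone of $T_\Delta\to L_\Delta$ defines a strict functor from $A$ to the category of complete resolutions over $R$. We obtain
$$\rho:\ A\longrightarrow D^b(R)\longrightarrow\mathcal T(R),$$
where $\rho$ corresponds to $T_\Delta$.

Under $H^*(A)\to\mathrm{Ext}^*_R(k,k)$, the $\xi_i$ go to the basis of $\mathrm{Ext}^1$ given by the coordinate tangent vectors, up to sign. The $\tau_l$ go to minus the Eisenbud operators of $k$, because $L_\Delta$ lifts to the ring defined by $f(x')-f(x)$. Together these classes form a basis of the homotopy Lie algebra of $R$, whose enveloping algebra is $\mathrm{Ext}^*_R(k,k)$ [Av, §10.2]. So the PBW monomials form a basis of $\mathrm{Ext}^*_R(k,k)$.

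The map $H^*(A)\to\mathrm{Ext}^*_R(k,k)$ is therefore surjective, and it is bijective by comparing dimensions. Thus $A$ is Morita equivalent to the subcategory $D^b_{fl}(R)$ of complexes with finite length cohomology.

The functor $D^b_{fl}(R)/\mathrm{Perf}_{fl}(R)\to D_{sg}(R)$ is fully faithful, and dense up to summands because the singularity is isolated [O1, 2.6, 2.7]. By Morita invariance and the universal property of dg quotients [Dr],
$$F\rho=G\rho\quad\Longrightarrow\quad F=G.$$

**The kernel.** Since $A$ is cofibrant, $F\rho$ is represented by a strict functor $A\to\mathcal T(S)$. Let $T_F$ be the corresponding complex. Assertion 2 follows from the construction.

Two strict functors $A\to\mathcal C$ agree in $\mathrm{Hqe}$ exactly when they are the two ends of a strict functor to the path category of $\mathcal C$ [Ta]. The objects of that category are homotopy equivalences, and its morphisms are triangular matrices.

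For $\mathcal C=\mathcal T(S)$, such a functor is a chain map $T\to T'$ that is a homotopy equivalence modulo $\mathfrak m$. By Lemma 2.1, applied to the endomorphism complex of the cone, this is the same as a homotopy equivalence. This proves assertion 1.

Now consider any strict functor $A\to\mathcal C$, with object $X$ and element $\mu$. Attach to it

* the graded $R$-module $H^*(\mathrm{End}(X)\widehat\otimes R,\ d+[\mu,-])$, and
* the algebra map $H^*(A)\to H^*\mathrm{End}(X)$.

By Lemma 2.1, composing with a strict quasi-equivalence does not change these data up to isomorphism. Neither does a homotopy, since both projections from the path category are quasi-equivalences. Hence $F\rho$ and $\rho$ have isomorphic data when $F$ is an equivalence. This proves assertion 3.

Finally, $\mathrm{Ext}^*_R(k,k)\to\widehat{\mathrm{Ext}}{}^*_R(k,k)$ is bijective in large degrees. It is injective because its source is free over $k[\tau]$. This proves assertion 4. ∎

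From now on $F$ is an equivalence, $T=T_F$ and $X=T/\mathfrak mT$.

## 5. Lifting the kernel

In Sections 5 and 6, assume $d\ge1$ or $c=1$.

**Lemma 5.1.** *The $s_l$ generate $H^2\mathrm{End}_P(T)$ over $R$. In $H^2\mathrm{End}_S(X)$, the $s_l$ and the $\tau_l$ are bases of the same subspace.*

*Proof.* The module $H^2\mathrm{End}_P(T)$ has $c$ generators, by Lemma 3.4 and Proposition 4.1. Its reduction map to $H^2\mathrm{End}_S(X)$ kills multiples of $\mathfrak m$. So any $c$ elements with linearly independent images generate it.

The $\tau_l$ have independent images, by Proposition 4.1(4). It remains to show that the $s_l$ do too. The algebra $H^{\ge0}\mathrm{End}_S(X)$ is finite-dimensional in each degree, so by (1) it is a finite $k[s]$-module. It contains the polynomial ring $k[\tau]$, so by growth it has dimension $c$ over $k[s]$. Hence no nonzero linear form in the $s_l$ annihilates it. ∎

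**Proposition 5.2.** *There are generators $h_1,\dots,h_c$ of $(f)\subset Q$ such that $T$ lifts to an acyclic complex of finite free modules over $\Lambda/(g-h)$.*

*Proof.* For each $j\ge1$ we construct elements $h_l\in(f)\subset Q$ and a lift $\partial$ to $\Lambda$ of the differential of $T$, such that
$$\partial^2=\sum_l(g_l-h_l)\sigma_l+\sum_{|\beta|=j}f^\beta o_\beta ,\tag{4}$$
where $\sigma_l$ reduces to a representative of $s_l$. For $j=1$, take $h=0$ and any lift. The $o_\beta$ then represent the $\tau_l$.

Suppose (4) holds. The sequence $f$ is regular on $\Lambda/(g-h)$, and $\partial$ commutes with $\partial^2$. Hence each $o_\beta$ reduces to a cocycle in $\mathrm{End}_P(T)$. By Lemma 5.1,
$$o_\beta\equiv\sum_lb_{\beta l}\sigma_l+[\partial,e_\beta]\pmod{(f,g)}$$
for some $b_{\beta l}\in Q$ and some maps $e_\beta$ of degree one. Put
$$\partial'=\partial-\sum_\beta f^\beta e_\beta,\qquad h'_l=h_l-\sum_\beta f^\beta b_{\beta l}.$$
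Since $(f,g)=(f,g-h')$ and $2j\ge j+1$, equation (4) holds for $\partial'$, $h'$ and $j+1$, with $\sigma'_l\equiv\sigma_l$ modulo $(f)^j$.

All matrix entries converge. The limit is a complex over $\Lambda/(g-h)$ whose reduction modulo the regular sequence $f$ is $T$. It is acyclic by Nakayama's lemma.

At the first step, the matrix $(b_{\beta l})$ expresses $\tau$ in terms of $s$, so it is invertible by Lemma 5.1. Later steps change $h$ only by elements of $(f)^2$. Hence $(h)=(f)$. ∎

## 6. Proof of Theorem A when $d\ge1$ or $c=1$

Rename $h$ as $f$, and use the notation of Section 3 for these generators. Put $P^+=\Lambda/(g-f)$. Let $K$ be the maximal Cohen–Macaulay $P^+$-module whose complete resolution is the lift of $T$.

The sequence $x$ is regular on $P^+$, hence on $K$. The $S$-module $M=K/xK$ has complete resolution $X$. Let $(Y,\delta)=Y_K$, a factorization of $t\cdot(g-f)$ over $\Lambda[t]$, and put $E=\mathrm{End}(Y)$. Then $Y/xY$ is a factorization attached to $M$, with $t_l$ acting on cohomology as $s_l$.

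### Step 1. The endomorphisms of the kernel

Differentiate $\delta^2=t\cdot(g-f)$ with respect to $x_i$. This shows that $\eta_i=-\partial\delta/\partial x_i$ satisfies $[\delta,\eta_i]=w_i$. We obtain a map of dg $Q[t]$-modules
$$\kappa:\mathrm{Kos}(w;Q[t])\to E,\qquad e_{i_1}\wedge\dots\wedge e_{i_r}\mapsto\eta_{i_1}\cdots\eta_{i_r}\quad(i_1<\dots<i_r).$$

Modulo $\mathfrak m$, the class of $\eta_i$ is $\pm\xi_i$. Indeed, both classes describe the self-extension $K\otimes_Qk[\epsilon]/(\epsilon^2)$ of $M$ along the $i$-th coordinate direction.

By Proposition 4.1(4) and Lemma 5.1, the map $\kappa\otimes_Qk$ is an isomorphism on cohomology in large degrees. Lemma 2.1, applied to the cone, gives the same for $\kappa$. Consequently
$$\mathcal H^0(E)=\mathcal O_Z\cdot\mathrm{id},\qquad\mathcal H^1(E)=0,$$
and $\kappa_{\mathfrak p}$ is a quasi-isomorphism at every closed point $\mathfrak p\in\mathbb P$.

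The action of $Q'$ on $\mathcal H^0(E)$ defines a $k$-algebra homomorphism
$$\bar\varphi:Q'\to H^0(Z,\mathcal O_Z)=Q/I .$$
Call a homomorphism $\varphi:Q'\to Q$ *admissible* if it lifts $\bar\varphi$. Such lifts exist because $Q'$ is a power series ring.

### Step 2. Restriction to an admissible graph

Let $\varphi$ be admissible. Put $z_i=y_i-\varphi(y_i)$ and $N=Y/zY$. Then $N$ is a factorization of $t\cdot(\varphi(g)-f)$ over $Q[t]$.

**Claim.** *At each closed point $\mathfrak p\in\mathbb P$, the reduced part $N'$ of $N_{\mathfrak p}$ has rank $2^{(n+n')/2}$, and $\delta_{N'}$ has entries in $\mathcal J_{\mathfrak p}$.*

By admissibility, $z_i\cdot\mathrm{id}$ is a boundary in the dg algebra $E_{\mathfrak p}$. So $z_i$ acts null-homotopically on $E_{\mathfrak p}$. Since $z$ is a regular sequence in $\Lambda$, (F2) gives quasi-isomorphisms
$$\mathrm{Kos}(w)_{\mathfrak p}\otimes{\textstyle\bigwedge} k^{n'}\to E_{\mathfrak p}\otimes{\textstyle\bigwedge} k^{n'}\cong E_{\mathfrak p}\otimes_\Lambda\mathrm{Kos}(z)\to\mathrm{End}(N_{\mathfrak p})\to\mathrm{End}(N').$$
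The two ends are reduced finite free complexes over $\mathcal O_{\mathbb P,\mathfrak p}$. By (F1), the composite is an isomorphism. Comparing ranks and applying (F3) proves the claim.

Since $N'\ne0$, squaring $\delta_{N'}$ shows that $t\cdot(\varphi(g)-f)$ is a section of $\mathcal J^2(1)$. Lemma 3.3 now gives
$$\varphi(g)=f+df\cdot b\qquad\text{for some } b\in IQ^n.\tag{5}$$

### Step 3. There is an admissible $\varphi$ with $\varphi(g)=f$

First suppose that $c\ge2$ or $f\in\mathfrak m^3$. Then $I\subset\mathfrak m^2$.

Let $D_\alpha$ be the maximal minors of $df$. Cramer's rule gives $n\times c$ matrices $C_\alpha$ with $df\cdot C_\alpha=D_\alpha\cdot\mathrm{id}$. Their entries lie in $\mathfrak m$ if $c\ge2$. Write $b=\sum D_\alpha b_\alpha$, and expand
$$f(x+v)=f+df\cdot v+\sum_{i,j}v_iv_jH_{ij}(x,v),\qquad H_{ij}\in k[[x,v]]^c.$$
If $f\in\mathfrak m^3$, choose the $H_{ij}$ without constant term.

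We look for $v=\sum D_\alpha v_\alpha$, with $v_\alpha\in Q^n$, such that $f(x+v)=f+df\cdot b$. It suffices to solve
$$v_\alpha=b_\alpha-\sum_{\beta,i,j}(v_\alpha)_i(v_\beta)_j\,C_\beta H_{ij}(x,v).$$
The $D_\alpha$ and the entries of $C_\beta H_{ij}(x,v)$ lie in $\mathfrak m$. So the right side is an $\mathfrak m$-adic contraction in $(v_\alpha)$, and a solution exists.

The substitution $\psi:x\mapsto x+v$ is an automorphism of $Q$, because $v\in\mathfrak m^2Q^n$. It is the identity modulo $I$, and $\psi(f)=\varphi(g)$ by (5). Thus $\psi^{-1}\varphi$ is admissible and sends $g$ to $f$.

It remains to treat $c=1$ with $f\notin\mathfrak m^3$. Here $k$ is algebraically closed. By the splitting lemma, we can choose coordinates in which
$$f=f_0(x')+\sum_{i\le r}(x''_i)^2,\qquad g=g_0(y')+\sum_{i\le r'}(y''_i)^2,$$
with $f_0,g_0$ of order at least three. By $(*)$, we have $r\le r'$.

The $x''_i$ lie in $I$. Also $\bar\varphi(y''_i)=0$, since $t\,\partial g/\partial y''_i$ is a boundary in $E$. So there is an admissible $\varphi$ with
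$$\varphi(y')\subset k[[x']],\qquad \varphi(y''_i)=x''_i\ \ (i\le r),\qquad\varphi(y''_i)=0\ \ (i>r).$$
Then $\varphi(g)-f=\varphi(g_0)-f_0$. Setting $x''=0$ in (5) gives the corresponding equation for $f_0$. Apply the preceding argument to $f_0$, and extend $\psi$ by fixing $x''$.

Fix from now on an admissible $\varphi$ with $\varphi(g)=f$.

### Step 4. The map $\varphi$ is an isomorphism

Put $w'_i=\sum_lt_l\,\varphi(\partial g_l/\partial y_i)$. Differentiating $\delta^2$ shows that $t\cdot\partial g/\partial y_i$ is a boundary in $E$. By admissibility, $w'_i$ therefore vanishes on $Z$.

The chain rule gives
$$w_j=\sum_{i=1}^{n'}\frac{\partial\varphi(y_i)}{\partial x_j}\,w'_i .$$
At a $k$-point of $\mathbb P_0$, the $w_j$ are minimal generators of $\mathcal J$, by Lemma 3.1. So the matrix $(\partial\varphi(y_i)/\partial x_j)(0)$ has rank $n$. Since $n'\le n$, we get $n'=n$, and $\varphi$ is an isomorphism.

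It induces an isomorphism $\varphi:S\to R$. Also $(w')=(w)$ in $Q[t]$.

### Step 5. The kernel is the graph of $\varphi$

Let $\Gamma=\Lambda/(z)\cong Q$. This is a $P^+$-module because $\varphi(g)=f$. Now $N$ is a complex, and
$$\mathrm{Hom}(Y,\Gamma[t])=N^\vee:=\mathrm{Hom}_{Q[t]}(N,Q[t]).$$

The $w_i$ act null-homotopically on $N^\vee$, through the $\eta_i$. At a closed point $\mathfrak p$, forgetting the parity grading, we obtain
$$H(N_{\mathfrak p}^\vee)^{\oplus2^n}\cong H\big(N_{\mathfrak p}^\vee\otimes\mathrm{Kos}(w)\big)\cong H(N'^\vee\otimes\mathcal O_{Z,\mathfrak p})\cong\mathcal O_{Z,\mathfrak p}^{\oplus2^n}.$$
The three isomorphisms come from (F2), Lemma 3.1 and Step 2, respectively.

So $\mathcal H^0(N^\vee)\oplus\mathcal H^1(N^\vee)$ is a line bundle on $Z$. The scheme $Z$ is connected by Lemma 3.3, so one summand is zero. Choose $p$ such that $\mathcal H^p(N^\vee)$ is a line bundle that is trivial on $\mathbb P_0$. By Lemma 3.2,
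$$\mathcal H^{p+2j}(N^\vee)\cong\mathcal O_Z(j),\qquad\mathcal H^{p+2j+1}(N^\vee)=0 .$$

Consider a generating section of $\mathcal H^p(N^\vee)$ in the spectral sequence (3). Its differentials land in the groups $H^{2j+1}(Z,\mathcal O_Z(-j))$ with $j\ge1$. These vanish by Lemma 3.2. Hence the section lifts to a morphism
$$u:K\to\Gamma[p]\quad\text{in } D_{sg}(P^+).$$

The Koszul factorization of $\Gamma$ shows that $\mathrm{Ext}_{P^+}^*(\Gamma,\Gamma)=H^*\mathrm{Kos}(w';Q[t])$. In large degrees this agrees with the free $Q[t]/(w)$-module on $\mathrm{id}$. Likewise, in large degrees $\widehat{\mathrm{Ext}}{}^*_{P^+}(K,\Gamma)$ agrees with the free $Q[t]/(w)$-module on $u$. Composition with $u$ is $Q[t]$-linear, so it is bijective in large degrees.

The cone $C$ of $u$ therefore satisfies $\widehat{\mathrm{Ext}}{}^i(C,\Gamma)=0$ for $i\gg0$. The residue field has a finite resolution by finite free $\Gamma$-modules, so $\widehat{\mathrm{Ext}}{}^i(C,k)=0$ for $i\gg0$. Thus $C$ is perfect, and $u$ is an isomorphism in $D_{sg}(P^+)$.

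The complete resolutions of $K$ and $\Gamma[p]$ are therefore homotopy equivalent. Reduce them modulo the regular sequence $f$. We find that $T_F$ is homotopy equivalent to the complete resolution of $R[p]$, with $S$ acting through $\varphi$. By Proposition 4.1, $F=\varphi_*[p]$. ∎

## 7. Proof of Theorem A when $d=0$ and $c\ge2$

By $(*)$, both rings are Artinian and $n=n'=c$. Let $M$ be an $S$-module representing $F(k)$. Then
$$B:=\widehat{\mathrm{Ext}}{}_S^{\ge0}(M,M)\cong\mathrm{Ext}^*_R(k,k).$$
In particular $B^0=k$, and $B$ has Hilbert series $(1+q)^c/(1-q^2)^c$.

The algebra $B$ is finite free over $k[\tau]$, so it is a Cohen–Macaulay module of dimension $c$ over the central ring of operators $k[\tau,s]$. It is finite over $k[s]$, hence free over $k[s]$.

We first show that $M$ is a shift of $k$.

**Step 1. Splitting.** Let $Y=Y_M$ over $Q'[t]$, and put $N=Y/yY$, a finite free dg $k[t]$-module.

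By (1) and (2), $H^0(\check C\otimes\mathrm{End}\,Y)=k$. So each $y_i$ is a boundary in the dg algebra $\check C\otimes\mathrm{End}\,Y$. Since $\mathrm{End}\,N\simeq\mathrm{End}\,Y\otimes\mathrm{Kos}(y)$, (F2) gives an isomorphism of $k[t]$-modules
$$H^*\mathrm{End}\,N\cong B\otimes{\textstyle\bigwedge}(k^c[1])\quad\text{in large degrees}.\tag{6}$$
So the cohomology sheaves of $\mathrm{End}\,N$ on $\mathbb P_k^{c-1}$ are sums of line bundles.

Let $N'$ be the reduced part of $N_{\mathfrak p}$. The complex $\mathrm{End}\,N'$ has free cohomology, so it receives a quasi-isomorphism from its cohomology. By (F1) and (F3), $N'$ has zero differential. Hence $\mathcal V_i=\mathcal H^i(N^\vee)$ is a vector bundle for $i=0,1$, and the Künneth formula holds for $\mathrm{End}\,N=N\otimes N^\vee$ on sheaves. By Krull–Schmidt, each $\mathcal End(\mathcal V_i)$ is a sum of line bundles.

This forces $\mathcal V_i$ to be a sum of line bundles; compare the splitting criteria of Luk–Yau and Kempf. Indeed, for a line $\ell$, the restriction $\mathrm{End}(\mathcal V_i)\to\mathrm{End}(\mathcal V_i|_\ell)$ is a surjection of finite-dimensional algebras. The orthogonal idempotents that split $\mathcal V_i|_\ell$ into line bundles therefore lift.

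**Step 2. Betti numbers.** By Step 1, $H^*(N^\vee)$ agrees in large degrees with $V\otimes k[t]$, for a finite-dimensional graded vector space $V$. By (6), and since $c\geq 2$, the Poincaré polynomial $v(q)$ of $V$ satisfies
$$v(q)v(q^{-1})=(1+q)^c(1+q^{-1})^c .$$
Unique factorization gives $v(q)=q^e(1+q)^c$ for some $e\in\mathbb Z$.

Consider the spectral sequence (3) converging to $\widehat{\mathrm{Ext}}{}_S^*(M,k)$.

* Its $H^0$ terms lie in total degrees $\ge e$, with dimension one in degree $e$.
* Its $H^{c-1}$ terms lie in total degrees at most $(e+c)-2c+(c-1)=e-1$, with dimension one in degree $e-1$.

There are no other terms. So the minimal complete resolution of $M$ has two adjacent terms of rank at most one. Neither is zero, since $M$ is not free. Hence $M$ is a shift of $S/(\sigma)$, for a nonzero element $\sigma$ of the maximal ideal $\mathfrak n$ of $S$.

**Step 3. Identifying $M$.** The stable endomorphism ring of $S/(\sigma)$ is $S/((\sigma)+\mathrm{ann}\,\sigma)$, and it equals $k$. So $\mathfrak n=(\sigma)+\mathrm{ann}\,\sigma$.

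Suppose $\sigma\notin\mathfrak n^2$. Choose coordinates with $y_1=\sigma$ and $y_2,\dots,y_c\in\mathrm{ann}\,\sigma$. The elements $y_1y_i\in(g)$, for $i\ge2$, are linearly independent modulo $(y)^3$. They are thus part of a minimal generating set of $(g)$, and so form a regular sequence. As they share a factor, $c=2$ and $(g)=(y_1y_2,g_2)$ for a suitable $g_2$. But then $S/(y_1)$ has a periodic resolution. This contradicts the unbounded growth of $\dim B^i$.

Therefore $\sigma\in\mathfrak n^2$, and Nakayama's lemma gives $\mathrm{ann}\,\sigma=\mathfrak n$. So $(\sigma)\cong k$, and $M$ is a shift of $k$.

**Step 4. The kernel.** Shift $F$ so that $F(k)\cong k$, and remove the contractible summands of $T$. Then $T/\mathfrak mT$ is the minimal complete resolution of $k$ over $S$.

Let $K$ be the cokernel of $T^{-1}\to T^0$. Its $R$-free resolution $T^{\le0}$ reduces modulo $\mathfrak m$ to a resolution of $k$. So $K$ is free of rank one over $R$, and $S$ acts on it through a homomorphism $\varphi:S\to R$.

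Up to sign, the $\xi_i\in\mathrm{Ext}^1_S(k,k)$ are the images of the coordinate tangent vectors under the tangent map of $\varphi$. They are linearly independent by Proposition 4.1(4), so $\varphi$ is surjective. The same argument for $F^{-1}$ gives a surjection $R\to S$. Comparing lengths, $\varphi$ is an isomorphism.

Proposition 4.1 gives $F=\varphi_*$. This completes the proof of Theorem A. ∎

## 8. Proofs of the corollaries

*Proof of Corollary B.* The first assertion is Theorem A with $S=R$.

Suppose $c\ge2$ and $\varphi_*[p]=\mathrm{id}$. Then $k[p]\cong k$ in $D_{sg}(R)$. The Betti numbers of $k$ are unbounded, so $p=0$.

By Proposition 4.1, the graph of $\varphi$ and the diagonal are isomorphic in $D_{sg}(R\widehat\otimes R)$. Hence both $y_i-x_i$ and $y_i-\varphi(x_i)$ annihilate $\mathsf H^0$, and so does their difference. Lemma 3.4 gives $\varphi(x_i)-x_i\in IR$. ∎

*Proof of Corollary C.* An equivalence commuting with the degree shift induces a Morita equivalence between the dg orbit categories for that shift [Ke, §9.3].

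Completion is a Morita equivalence from the orbit category of $D^{gr}_{sg}(B)$ to $D_{sg}(\widehat B)$; compare [KMV, Appendix A]. It is fully faithful because the stable Ext modules have finite length. Its image contains $k$, which generates $D_{sg}(\widehat B)$ up to summands.

The categories $D_{sg}(\widehat B)$ and $D_{sg}(\widehat {B'})$ are idempotent complete, so they are equivalent. Theorem A gives $\widehat B\cong\widehat{B'}$. Passing to associated graded rings gives $B\cong B'$ as graded algebras. ∎
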